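# A proof of the Motzkin–Schmidt strip conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motzkin and W. M. Schmidt conjectured that among any $n$ points in the unit square, some three lie in a strip of width $o(1/n)$. We prove this with width $n^{-1}\exp(-(\log n)^{\gamma})$ for an absolute $\gamma>0$. We also show, by a short separate argument, that the optimal constant in Koldobsky's lattice slicing inequality is linear in the dimension.

## 1. Introduction

Klartag and Livshyts [KL] proved that Koldobsky's slicing inequality is sharp by constructing finite sets with few points in every thin strip. They close with the question, due to Frankl, Nagy and Naszódi [FNN], of how few points this can be. They note that their method says nothing about the dependence on the size of the set.

Let $\Phi_k(n)$ be the least $w$ such that any $n$ points in $[0,1]^2$ include $k$ points in a closed strip of width $w$. Pigeonholing gives $\Phi_k(n)\le (k-1+o(1))/n$. The planar conjecture in [FNN] is equivalent to $\Phi_k(n)=o(1/n)$ for every $k\ge3$. The first case, $k=3$, is the *Motzkin–Schmidt conjecture*, which goes back to the 1960s; see [BMP, §11.2] and [CPZ, §7].

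The best previous results were the following.

- Beck [B] proved the conjecture for sets with one point in each cell of a $\sqrt n\times\sqrt n$ grid. In 2002 he announced a bound $O(n^{-1}(\log n)^{-1/10})$ for all sets, but according to [BG] the argument had a gap that was not closed.
- Bhowmick and Gottwald [BG] recently proved $10^{-13}n^{-194/103}\le\Phi_3(n)\le(3/4+o(1))/n$.

Thus, for general sets, the pigeonhole bound had been improved only by a constant factor.

**Theorem 1.** *Let $\gamma=10^{-6}$. For all sufficiently large $n$,*
$$\Phi_3(n)\le \frac1n\exp\bigl(-(\log n)^{\gamma}\bigr).$$

We have not optimized $\gamma$. Our proof does not treat $k\ge4$, and those cases remain open.

The theorem transfers to the spherical setting of [KL]: any $n$ points of $\mathbb S^2$ include three in a zone $\{x:|\langle x,v\rangle|\le o(1/n)\}$ with $|v|=1$. Indeed, after changing signs, at least $n/3$ of the points project centrally to one face of the cube $[-1,1]^3$, and Theorem 1 applies on that face.

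The other discrete problem mentioned in [KL] is Koldobsky's lattice slicing problem.

**Theorem 2.** *There is an absolute constant $C$ with the following property. If $\mathcal K\subset\mathbb R^d$, $d\ge2$, is an origin-symmetric convex body whose integer points span $\mathbb R^d$, then for some $z\ne0$,*
$$|\mathcal K\cap\mathbb Z^d|\le Cd\,\operatorname{vol}(\mathcal K)^{1/d}\,|\mathcal K\cap z^\perp\cap\mathbb Z^d|.$$

The factor $d$ is necessary, as the cross-polytope shows [AHZ]. Regev [Re] proved the inequality when $\operatorname{vol}(\mathcal K)\le e^{O(d^2)}$. For general bodies, Freyer and Henk [FH] obtained the factor $O(d^3\log^2d)$. Section 8 supplies the missing range of volumes and is independent of the other sections.

**Outline of the proof of Theorem 1.** Rescale so that no three points lie within distance 1 of a line.

1. Such a set has small additive energy in every sufficiently large square. Otherwise Sanders's Bogolyubov–Ruzsa lemma would place too many points along an arithmetic progression (Section 3).
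2. Suppose the set is concentrated in few squares of a suitable size. Collinearity is then locally a linear condition. Small additive energy makes the normalized number of nearly collinear triples almost independent of the precision. This number is zero at precision 1, so it is small at coarser precision too (Section 4).
3. This proves the theorem for sets that look one-dimensional at all scales, which we call flat (Section 5).
4. A close pair of points forces a cone to be empty. Many parallel empty cones would produce a flat set, so there are few of them. An $L^2$ estimate then shows that a general counterexample contains many of the triples excluded in step 2 (Sections 6 and 7).

Empty regions determined by close pairs, and the comparison of scales by orthogonality, come from the work of Schmidt [Sc] and Roth [Ro] on Heilbronn's problem. The second idea is now called the high–low method; see [CPZ].

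## 2. Preliminaries

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute, and *large* means larger than a suitable absolute constant. The *dyadic* numbers are $1,2,4,\dots$, and $N$ is always large and dyadic. For dyadic $r$, an *$r$-square* is a set $rz+[0,r)^2$ with $z\in\mathbb Z^2$.

Write $p=(x_p,y_p)$ and $\pi_sp=y_p-sx_p$, and let $s(a,c)$ be the slope of the line $ac$. For any vector $v$ and any $h>0$,
$$\operatorname{meas}\{s\in[-1,1]:|\pi_sv|\le h\}\lesssim \frac h{\max(|v|,h)}.\tag{1}$$
Indeed, the measure is at most $\min(2,2h/|x_v|)$, and the set is empty unless $|v|\le2|x_v|+h$.

A finite set $P\subset\mathbb R^2$ is **admissible** if no three of its points lie in a strip $\{p:|\pi_sp-t|\le1\}$. It is **strongly admissible** if no three of its points lie within Euclidean distance 1 of a line. Strong admissibility implies admissibility and is invariant under isometries. Admissibility is invariant under translations and under the maps $p\mapsto(\alpha x_p,\pi_sp)$, $\alpha\neq0$.

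For admissible $P$, all $s,t\in\mathbb R$ and all $r\ge1$,
$$\#\{p\in P:|\pi_sp-t|\le r\}\le4r.\tag{2}$$
In particular, a disc of radius $r\ge 1$ contains $O(r)$ points of $P$.

If $x_c\ne x_a$, let $\Delta(a,b,c)$ be the signed vertical distance from $b$ to the line $ac$. For every $s$,
$$\Delta(a,b,c)=\pi_s(b-a)-\frac{x_b-x_a}{x_c-x_a}\,\pi_s(c-a).\tag{3}$$
For distinct points of an admissible set with $x_b,x_c\ne x_a$,
$$|\Delta(a,b,c)|=|s(a,b)-s(a,c)|\,|x_b-x_a|>1.\tag{4}$$

Put
$$\phi_r(t)=r^{-1}(1-|t|/r)_+,\qquad \psi_r=\phi_{2r}-\phi_r,\qquad \omega(u)=\min(u^2,u^{-2}).$$
Since $\widehat{\phi_r}(\xi)=(\sin(\pi r\xi)/\pi r\xi)^2$, we have
$$|\widehat{\psi_r}(\xi)|^2+r^2|\widehat{\psi_r'}(\xi)|^2\lesssim\omega(r\xi).\tag{5}$$
For a finite multiset $Z\subset\mathbb R^2$, let $\widehat Z_s(\xi)=\sum_{z\in Z}e^{-2\pi i\xi\,\pi_sz}$.

**Lemma 3.** *For every $r>0$,*
$$\int_{-4}^4\int_{\mathbb R}|\widehat Z_s(\xi)|^2\omega(r\xi)\,d\xi\,ds\lesssim \frac1r\,\#\{(z,z')\in Z^2:|z-z'|\le r\}.$$

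*Proof.* By scaling, assume $r=1$. The substitution $\zeta=(-s\xi,\xi)$ has Jacobian $|\xi|$. So the left side is at most a constant times
$$\int_{\mathbb R^2}\Bigl|\sum_ze^{-2\pi i\zeta\cdot z}\Bigr|^2(1+|\zeta|)^{-3}\,d\zeta.$$
Fix a Schwartz function $g\ge0$ with $g\ge1$ on $[0,1]^2$ and $\hat g$ supported in the unit disc. For $k\in\mathbb Z^2$, expanding the square gives
$$\int\Bigl|\sum_ze^{-2\pi i\zeta\cdot z}\Bigr|^2g(\zeta-k)\,d\zeta\lesssim\#\{(z,z'):|z-z'|\le1\}.$$
Sum over $k$ with the summable weights $(1+|k|)^{-3}$. ∎

A set $P\subset[0,N)^2$ is **$K$-flat** if both of the following hold:

- for each dyadic $r\le N$, it meets at most $KN/r$ of the $r$-squares;
- each vertical strip of width $r\ge1$ contains at most $Kr$ of its points.

It is **$K$-rich at scale $r$** if every $r$-square that meets it contains at least $r/K$ of its points.

We use three results about a finite nonempty set $Y\subset\mathbb Z^2$ and a number $\tau\ge2$.

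- *Balog–Szemerédi–Gowers* [TV, §2.5]. If $z_1+z_2=z_3+z_4$ has at least $|Y|^3/\tau$ solutions in $Y$, then some $Y'\subset Y$ satisfies $|Y'|\ge\tau^{-O(1)}|Y|$ and $|Y'+Y'|\le\tau^{O(1)}|Y'|$.
- *Plünnecke–Ruzsa* [TV, §6.5]. If $|Y+Y|\le\tau|Y|$, then $|3Y-2Y|\le\tau^5|Y|$.
- *Sanders* [Sa, Theorem 1.1]. If $|Y+Y|\le\tau|Y|$, then $2Y-2Y$ contains a proper generalized arithmetic progression of rank $O(\log^6\tau)$ and size at least $\exp(-O(\log^7\tau))|Y|$.

## 3. Small additive energy

For finite $B\subset\mathbb R^2$, let
$$E_w(B)=\#\{(b_1,b_2,b_3,b_4)\in B^4:|b_1+b_2-b_3-b_4|\le w\}.$$

**Lemma 4.** *Let $Q$ be large, and let $w\le\rho\le N$ be dyadic with $\rho/w\ge\exp(\log^8Q)$. Suppose that $P\subset[0,N)^2$ is either*

*(i) strongly admissible, or*

*(ii) admissible, $Q$-flat, and $Q$-rich at every dyadic scale $r\le N$.*

*If $B$ is the part of $P$ in a $\rho$-square, then $E_w(B)\le\rho^3w/Q$.*

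*Proof.* Suppose not, and put $\beta=\rho/w$. Let $\nu(z)$ be the number of points of $B$ in $wz+[0,w)^2$. By (2), $\nu\lesssim w$ and $\sum\nu\lesssim\rho$.

By Cauchy–Schwarz, the sum of $\prod_i\nu(z_i)$ over $z_1+z_2-z_3-z_4=u$ is largest when $u=0$. Only $O(1)$ values of $u$ contribute to $E_w(B)$. Hence
$$\sum_{z_1+z_2=z_3+z_4}\ \prod_i\nu(z_i)\gtrsim\rho^3w/Q.$$
Let $Y=\{z:\nu(z)\ge w/Q^2\}$. The terms with some $z_i\notin Y$ contribute $O(\rho^3w/Q^2)$. So $Y$ contains $\gtrsim\beta^3/Q$ additive quadruples, and $\beta/Q\lesssim|Y|\lesssim Q^2\beta$.

Balog–Szemerédi–Gowers gives $Y'\subset Y$ with $|Y'|\ge Q^{-O(1)}\beta$ and $|Y'+Y'|\le Q^{O(1)}|Y'|$. Sanders's theorem gives a proper progression $\Pi\subset2Y'-2Y'$ of rank $O(\log^6Q)$ and size at least $\beta^{1/2}$. Its longest side has $m$ terms, where $\log m\gtrsim\log^2Q$. Thus $m$ exceeds any fixed power of $Q$.

By Plünnecke–Ruzsa, $|Y'-\Pi|\le Q^{O(1)}|Y'|$. Since
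$$\sum_{z\in Y'-\Pi}|Y'\cap(z+\Pi)|=|Y'||\Pi|,$$
the set $Y'$ has density at least $Q^{-O(1)}$ in some translate of $\Pi$. Splitting this translate along its longest side gives an $m$-term arithmetic progression with at least $Q^{-O(1)}m$ terms in $Y$.

In case (i), the $w$-squares of these terms lie within $2w$ of a line and contain at least $Q^{-O(1)}mw$ points. Strong admissibility allows only $O(w)$ such points, a contradiction.

In case (ii), let $v$ be $w$ times the common difference. Choose dyadic $r$ with $r\le\|v\|_\infty<2r$, so that $w\le r\le\rho$. Distinct terms give $w$-squares lying in distinct $r$-squares. By richness, at least $Q^{-O(1)}mr$ points of $P$ lie within $2r$ of a translate of the segment $[0,mv]$.

If $|x_v|\le r/\sqrt m$, these points lie in a vertical strip of width $O(r\sqrt m)$. Otherwise the segment has slope at most $2\sqrt m$ in absolute value, so they lie in a strip as in (2) of vertical width $O(r\sqrt m)$. Either way there are $O(Qr\sqrt m)$ of them. Hence $m\le Q^{O(1)}$, again a contradiction. ∎

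## 4. There are few nearly collinear triples

Define $\mathcal N(P;h,D,\Lambda)$ to be the integral over $s\in[-1,1]$ of the number of triples $(a,b,c)\in P^3$ satisfying
$$|\pi_s(b-a)|\le h,\quad|\pi_s(c-a)|\le h,\quad|x_b-x_a|\ge D,\quad|x_c-x_a|\ge\Lambda|x_b-x_a|.$$
For admissible $P\subset[0,N)^2$, (2) gives the trivial bound $O(h^2N)$.

**Proposition 5.** *Let $K\ge\log N$ be large, let $h$ be dyadic, and let $L$ be the least dyadic number with $L\ge\exp(\log^9K)$. For $P\subset[0,N)^2$, the bound*
$$\mathcal N(P;h,D,\Lambda)\lesssim h^2N/K^{20}$$
*holds in each of the following cases.*

*(i) $P$ is strongly admissible and meets at most $KN/\rho$ of the $\rho$-squares, for some dyadic $\rho\ge4Lh$. Here $D=\rho^3$ and $\Lambda=\rho^2$.*

*(ii) $P$ is admissible and $K$-flat. Here $D=L^3h$ and $\Lambda=2$.*

*Proof.* We may assume $D\le N$.

**Step 1: pruning.** Put $K_1=K^{22}$. Repeatedly delete all the points of any occupied $r$-square containing fewer than $r/K_1$ points. Use only $r=\rho$ in case (i), and all dyadic $r\le N$ in case (ii).

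Each square is emptied at most once, so $O(KN\log N/K_1)=O(N/K^{20})$ points are deleted. By (2), each point contributes $O(h^2)$ to $\mathcal N$. We may therefore assume that $P$ is $K_1$-rich at these scales.

**Step 2: a smoothed count.** Put $\rho_*=\rho$ in case (i) and $\rho_*=4Lh$ in case (ii). Let $\mathcal T$ be the set of $(a,b,c)\in P^3$ for which the $\rho_*$-squares of $a$ and $b$ contain points $a'$ and $b'$, respectively, with
$$|x_{b'}-x_{a'}|\ge D,\qquad|x_c-x_{a'}|\ge\Lambda|x_{b'}-x_{a'}|,\qquad|s(a',b')|\le2.$$
Since $D/\rho_*$ is large, every triple in $\mathcal T$ satisfies
$$|x_b-x_a|\ge D/2,\qquad|x_c-x_a|\ge\tfrac34\Lambda|x_b-x_a|,\qquad|s(a,b)|\le3.\tag{6}$$
Let $R(a,c)$ be the largest dyadic number not exceeding the horizontal distance from $c$ to the centre of the $\rho_*$-square of $a$. Then $R(a,c)\asymp|x_c-x_a|$ on $\mathcal T$. Set
$$T_w=\sum_{(a,b,c)\in\mathcal T}\frac{\phi_w(\Delta(a,b,c))}{R(a,c)}.$$
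By (4), $T_1=0$.

A triple counted in $\mathcal N$ belongs to $\mathcal T$ and has $|\Delta|\le2h$, by (3). It is counted for a set of slopes of measure $O(h/R(a,c))$. Hence $\mathcal N\lesssim h^2T_{4h}$. By telescoping, it suffices to prove
$$|T_{2w}-T_w|\lesssim N/K^{21}\qquad\text{for dyadic }w\le2h.\tag{7}$$

Fix $w$. In case (ii), put $\rho=Lw$. In both cases put $\beta=\rho/w$. Then $\beta\ge L$, $\rho\le\rho_*$ and $D\gtrsim\rho\beta^2$.

A *cell* is a nonempty intersection of $P$ with a $\rho$-square. There are $O(K_1N/\rho)$ cells. Both membership in $\mathcal T$ and the weight $R(a,c)$ depend on $a$ and $b$ only through their cells.

**Step 3: linearization.** Fix cells $A,B$ and a dyadic $R$. Let $\mathcal C$ be the set of $c$ such that $A\times B\times\{c\}\subset\mathcal T$, the weight $R(a,c)$ equals $R$ for $a\in A$, and $\psi_w(\Delta(a,b,c))\ne0$ for some $a\in A$, $b\in B$. Assume that $\mathcal C$ is nonempty.

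Choose $a_0\in A$ and $b_0\in B$, and put $\ell=|x_{b_0}-x_{a_0}|$ and $s_0=s(a_0,b_0)$. By (6), $R\gtrsim\ell\gtrsim\rho\beta^2$ and $|s_0|\le3$.

For $c\in\mathcal C$, write $\sigma=s(a_0,c)$ and
$$u_c=\pi_\sigma(b_0-a_0)=(s_0-\sigma)(x_{b_0}-x_{a_0}).$$
Formula (3) with slope $\sigma$ gives the exact identity
$$\Delta(a,b,c)=u_c+\pi_\sigma(b-b_0)-\lambda\,\pi_\sigma(a-a_0),\qquad \lambda=1-\frac{x_b-x_a}{x_c-x_a}\in[\tfrac13,\tfrac53].\tag{8}$$
Taking $a,b$ with $|\Delta|<2w$, we get $\ell|\sigma-s_0|\lesssim\rho(1+|\sigma|)$. Since $\ell/\rho$ is large,
$$|\sigma-s_0|\lesssim\rho/\ell,\qquad|u_c|\lesssim\rho.\tag{9}$$
Confining $u_c$ to an interval of length $w$ confines $\sigma$ to an interval of length $w/\ell$. It therefore confines $c$ to a strip of vertical width $O(wR/\ell)$. By (2),
$$\#\{c\in\mathcal C:u_c\in[t,t+w]\}\lesssim wR/\ell\quad(t\in\mathbb R),\qquad|\mathcal C|\lesssim\rho R/\ell.\tag{10}$$

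We claim that $\mathcal C$ splits into $O(K_1)$ groups, on each of which $\lambda=\lambda_0+O(\beta^{-2})$ for all $a\in A$ and $b\in B$. Here $\lambda_0\in[\frac13,\frac53]$ depends only on the group.

In case (i), one group with $\lambda_0=1$ suffices, by (6). In case (ii), choose dyadic $r\asymp\rho R/\ell$, noting that $r\le N$, and group the points by $r$-squares. By (9), these squares lie in a strip of slope $s_0$ and vertical width $O(r)$. Richness and (2) show that there are $O(K_1)$ of them. Within a group, $\lambda$ varies by
$$O\bigl(\rho/R+\ell(r+\rho)/R^2\bigr)=O(\beta^{-2}).$$
This proves the claim.

Fix a group and a slope $s\in I_{AB}:=[s_0,s_0+\rho/\ell]\subset[-4,4]$. Define
$$\Psi(u)=\sum_{a\in A,\,b\in B}\psi_w\bigl(u+\pi_s(b-b_0)-\lambda_0\pi_s(a-a_0)\bigr).$$
Replacing $(\sigma,\lambda)$ by $(s,\lambda_0)$ in the last two terms of (8) causes an error $O(\rho/\beta^2)=O(w/\beta)$. The function $\psi_w$ is $O(w^{-2})$-Lipschitz. For fixed $c$, (2) shows that only $O(\rho w)$ pairs $(a,b)$ give a nonzero term before or after the replacement. Hence, for $c$ in the group,
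$$\sum_{a\in A,\,b\in B}\psi_w(\Delta(a,b,c))=\Psi(u_c)+O(\rho/\beta).\tag{11}$$

**Step 4: cancellation.** For each cell $B$, put
$$V_B(s)=\Bigl(\rho^{-3}\int|\widehat B_s(\xi)|^4\omega(w\xi)\,d\xi\Bigr)^{1/2}.$$
Apply Lemma 3 to the multiset $B+B$, and then Lemma 4 with $Q=K^{200}$. This gives
$$\int_{-4}^4V_B(s)\,ds\lesssim\bigl(\rho^{-3}w^{-1}E_w(B)\bigr)^{1/2}\le K^{-100}.\tag{12}$$

We have $|\widehat\Psi(\xi)|=|\widehat{\psi_w}(\xi)|\,|\widehat B_s(\xi)|\,|\widehat A_s(\lambda_0\xi)|$. Plancherel's theorem, (5) and the inequality $X^2Y^2\le X^4+Y^4$ give
$$\|\Psi\|_2+w\|\Psi'\|_2\lesssim\rho^{3/2}\bigl(V_A(s)+V_B(s)\bigr).$$
Also $|\Psi(u)|\le\int_u^{u+w}(w^{-1}|\Psi|+|\Psi'|)$. By (9), (10) and Cauchy–Schwarz,
$$\sum_c|\Psi(u_c)|\lesssim\frac R\ell\,\rho^{1/2}\bigl(\|\Psi\|_2+w\|\Psi'\|_2\bigr)\lesssim\frac{R\rho^2}\ell\bigl(V_A(s)+V_B(s)\bigr).$$
By (10) and (11), the contribution of the group to $T_{2w}-T_w$ therefore has absolute value
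$$\lesssim\frac{\rho^2}\ell\bigl(\beta^{-1}+V_A(s)+V_B(s)\bigr).$$
This holds for every $s\in I_{AB}$. Averaging over $s$ and summing over groups bounds the contribution of $(A,B,R)$ by a constant times
$$K_1\rho\int_{I_{AB}}\bigl(\beta^{-1}+V_A(s)+V_B(s)\bigr)\,ds.$$

If $s\in I_{AB}$, then $|\pi_s(b_0-a_0)|\le\rho$. So, given $s$ and one of the two cells, richness and (2) leave $O(K_1)$ choices for the other. Summing over all cells and the $O(\log N)$ values of $R$, and using (12), we obtain
$$|T_{2w}-T_w|\lesssim K_1^3N\log N\,(\beta^{-1}+K^{-100})\lesssim N/K^{33}.$$
This proves (7). ∎

## 5. Flat sets

Put $\Gamma(N)=\exp((\log N)^{1/12})$.

**Proposition 6.** *Every admissible $\Gamma(N)$-flat set $P\subset[0,N)^2$ has fewer than $N/\Gamma(N)$ points.*

*Proof.* Put $K=\Gamma(N)$ and suppose that $|P|\ge N/K$. Let $L$ be as in Proposition 5, and let $S$ be the least dyadic number with $S\ge K^4$. Note that $K\ge\log(SN)$.

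We first find a scale at which close pairs are negligible. The function
$$\mathcal E(r)=\sum_{a,b\in P}\frac1{\max(|a-b|,r)}$$
is nonincreasing. By (2), $\mathcal E(1)\lesssim|P|\log N$. Also $\mathcal E(N)\ge|P|^2/(2N)\ge|P|/(2K)$. Thus $\mathcal E(1)/\mathcal E(N)\lesssim K^2$.

There are $\gtrsim\log^3K$ powers of $4SL^3$ in $[1,N]$. So one of them, $h$, satisfies
$$\mathcal E(h)-\mathcal E(4SD)\lesssim\mathcal E(h)/\log^2K,\qquad\text{where }D=L^3h.$$
Call a pair $(a,b)$ *near* if $|a-b|\le2SD$, allowing $a=b$. Then
$$\sum_{\text{near}}\frac1{\max(|a-b|,h)}\le2\bigl(\mathcal E(h)-\mathcal E(4SD)\bigr)\lesssim\frac{\mathcal E(h)}{\log^2K}.\tag{13}$$
Call a pair *steep* if it is not near and $|y_a-y_b|>\frac S2|x_a-x_b|$. For $r\ge S$, the vertical strip condition shows that each $a$ has $O(Kr/S)$ steep partners within distance $r$. Hence
$$\sum_{\text{steep}}\frac1{|a-b|}\lesssim\frac{|P|K\log N}S\lesssim\frac{\mathcal E(h)}K.\tag{14}$$

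Equip the family of strips $\{p:t\le\pi_sp<t+h\}$, for $|s|\le S$ and $t\in\mathbb R$, with the measure $d\mu=h^{-2}(1+|s|)^{-1}ds\,dt$. The strips containing both $a$ and $b$ have measure
$$\kappa(a,b)=h^{-2}\int_{-S}^S\bigl(h-|\pi_s(a-b)|\bigr)_+\frac{ds}{1+|s|}.$$
Always $\kappa\lesssim(\log K)/h$. If $|a-b|\ge2h$, then $|a-b|\le2(1+|s|)|x_a-x_b|$ on the support of the integrand, so $\kappa\le2/|a-b|$.

If the pair is neither near nor steep, then $|x_a-x_b|\ge h$. The function $(h-|\pi_s(a-b)|)_+$ is then supported within 1 of $s(a,b)$, and hence inside $[-S,S]$. In this case $\kappa\gtrsim1/|a-b|$.

For a strip, let $m$ be its number of points of $P$. Let $q$ be its number of ordered pairs with $|x_a-x_b|<D$, including equal pairs. All such pairs are near. By (13), (14) and the bounds on $\kappa$,
$$\int q\,d\mu\lesssim\frac{\mathcal E(h)}{\log K},\qquad\int m^2\,d\mu\gtrsim\mathcal E(h),\qquad\int m\,d\mu\lesssim\frac{|P|\log K}h.$$
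So the strips with $q\le m^2/6$ carry at least half of $\int m^2d\mu$.

Let $\theta$ be the number of ordered triples in a strip whose three horizontal distances are all at least $D$. When $q\le m^2/6$, we have $\theta\ge m^3-3qm\ge m^3/2$. Cauchy–Schwarz gives
$$\int\theta\,d\mu\gtrsim\frac{(\int m^2d\mu)^2}{\int m\,d\mu}\gtrsim\frac{h|P|}{K^2\log K}\ge\frac{hN}{K^4}.\tag{15}$$

Label each such triple so that $b$ is horizontally in the middle and $a$ is the end horizontally nearer to $b$. Then $|x_c-x_a|\ge2|x_b-x_a|$.

The set $P^*=\{(Sx_p,y_p):p\in P\}$ is admissible and $K$-flat as a subset of $[0,SN)^2$, and the stretch turns slope $s$ into $s/S$. Proposition 5(ii) gives
$$\int\theta\,d\mu\le\frac{6S}h\,\mathcal N(P^*;h,D,2)\lesssim\frac{S^2hN}{K^{20}}\lesssim\frac{hN}{K^{12}}.$$
This contradicts (15). ∎

Let $F(X)$ be the least dyadic number with $F(X)\ge\exp(\log^{13}X)$. For large $X$,
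$$\Gamma(F(X))\ge X^{100}.\tag{16}$$
We need two consequences of Proposition 6.

**Lemma 7.** *Let $M$ be large and $N\ge F(M)$. If $P\subset[0,N)^2$ is strongly admissible, then at most $N/M$ of its points are within distance $M$ of another point of $P$.*

*Proof.* Give each such point $a$ a partner $b\ne a$ with $|a-b|\le M$. Split these points into $O(M)$ classes, so that within a class the directions $ab$ lie within angle $1/(2M)$ of a fixed direction. Fix a class $Z$. After an isometry, that direction is horizontal and $P\subset[0,2N)^2$.

Let $a,c\in Z$ with $|a-c|>M$, and let $b$ be the partner of $a$. Then $b\neq c$, so $b$ is at distance more than 1 from the line $ac$. The angle between the lines $ab$ and $ac$ thus exceeds $1/M$. So $ac$ makes an angle of at least $1/(2M)$ with the horizontal, and $|a-c|\le4M|y_a-y_c|$.

The part of $Z$ in a row of $r$-squares therefore has diameter at most $4Mr$. Vertical strips of width $r\ge1$ contain $O(r)$ points, by strong admissibility. Hence $Z$ is $O(M)$-flat, and Proposition 6 gives $|Z|\le2N/M^{100}$. Sum over the classes. ∎

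Call an ordered pair $(a,b)\in P^2$ **$(H,\ell)$-primitive** if $\ell\le|x_b-x_a|<2\ell$ and no $p\in P\setminus\{a\}$ satisfies both
$$|x_p-x_a|\le\ell/2\qquad\text{and}\qquad|\pi_{s(a,b)}(p-a)|\le H/2.$$

**Lemma 8.** *Let $P$ be admissible, let $H$ be large and dyadic, and let $\ell>0$. For every $s\in\mathbb R$ and every interval $I$, the number of $(H,\ell)$-primitive pairs with $|s(a,b)-s|\le1/(4\ell)$ and $\pi_sa\in I$ is $O((|I|+H)/\Gamma(H))$.*

*Proof.* It suffices to treat $|I|=H/8$. These pairs satisfy $|\pi_s(b-a)|\le1/2$, so by admissibility $a$ determines $b$. Let $Z$ be the set of first points $a$, and let $a,c\in Z$ be distinct.

If $|x_c-x_a|\le\ell/2$, then $|\pi_{s(a,b)}(c-a)|\le H/8+1/8$, contradicting primitivity. If $|x_c-x_a|\ge2\ell$, then $c\ne b$, and (4) gives $|s(a,c)-s|\ge1/(4\ell)$. In that case $|x_c-x_a|\le4\ell|\pi_s(c-a)|$.

The image of $Z$ under $p\mapsto(x_p/\ell,\pi_sp)$ is thus an admissible set in which any two distinct points $(x,y)$, $(x',y')$ satisfy
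$$\tfrac12<|x-x'|\le\max(2,4|y-y'|),\qquad |y-y'|\le H/8.$$
A translate of it is an $O(1)$-flat subset of $[0,H)^2$. Apply Proposition 6. ∎

## 6. Sparse sets

Call $P\subset[0,N)^2$ **$(H,r_0)$-sparse** if
$$\#\{(a,b)\in P^2:0<|a-b|\le r\}\le rN/H^2\qquad\text{for all }1\le r\le r_0.$$

Given $H$, a *link* is a triple $(s,a,c)$ with $s\in[-1,1]$, distinct $a,c\in P$, and $|\pi_s(c-a)|\le H$. We measure sets of links, and sets of pairs $(a,s)$, using Lebesgue measure in $s$ and counting measure on points.

Let $\ell(a,s)$ be the minimum of $|x_b-x_a|$ over all links $(s,a,b)$. Given $r_0$, call a link $(s,a,c)$ *good* if
$$\ell(a,s)\ge r_0/4\qquad\text{and}\qquad|x_c-x_a|\ge r_0^{4/5}\,\ell(a,s),$$
and *bad* otherwise.

**Proposition 9.** *Let $G\ge\log N$ be large, let $H=F(G)$, and let $r_0\ge H^{10}$. If $P\subset[0,N)^2$ is strongly admissible and $(H,r_0)$-sparse, then:*

*(a) the bad links have measure $O(HN/G^3)$;*

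*(b) $P$ is $(G,r_0^{7/4})$-sparse.*

*Proof of (a).* If $\ell(a,s)<r_0/4$, there is a link $(s,a,b)$ with $|a-b|\le r_0$. By (1) and sparsity, these pairs $(a,s)$ have measure $O(N\log N/H)$. Each belongs to $O(H)$ links, so they contribute $O(GN)$, which is acceptable.

Split the remaining bad links into $O(G^2)$ classes according to dyadic $\ell$ and $R$ with
$$\ell\le\ell(a,s)<2\ell,\qquad R\le|x_c-x_a|<2R.$$
Put $\Lambda=R/\ell$. Then $\ell\ge r_0/8$ and $1\le\Lambda\le2r_0^{4/5}$. We show that each class has measure $O(HN/G^5)$.

**Case 1: $\Lambda\le H/G^5$.** Fix $s$ and $c$. Among the possible points $a$, those with $\pi_s(a-c)\in[0,H]$ have $\ell$-separated $x$-coordinates, since $\ell(a,s)\ge\ell$. The same holds for $[-H,0]$. There are therefore $O(\Lambda)$ choices of $a$, and the class has measure $O(\Lambda N)$.

**Case 2: $\Lambda>H/G^5$.** Put $W=H\Lambda$, and note that $16W\le r_0$. Partition the plane into vertical slabs $X$ of width $R/2$, and define
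$$f_r^X(s,t)=\sum_{c\in P\cap X}\phi_r(t-\pi_sc).$$
All norms below are in $L^2([-4,4]\times\mathbb R)$. For $H/(16G^5)\le r\le r_0$, Lemma 3, (5) and sparsity give
$$\sum_X\|f^X_{2r}-f^X_r\|^2\lesssim\frac{|P|+rN/H^2}r\lesssim\frac{G^5N}H.$$
Put $g_1^X=f^X_{4H}-f^X_W$ and $g_2^X=f^X_{16W}-f^X_{\Lambda/16}$. Each is, up to sign, a sum of $O(G)$ such differences. Hence
$$\sum_X\bigl(\|g_1^X\|^2+\|g_2^X\|^2\bigr)\lesssim G^7N/H.\tag{17}$$

Let $\mathcal A_X$ be the set of $(a,s)$ such that $\ell\le\ell(a,s)<2\ell$ and the distance from $a$ to $X$ lies in $[R/2,2R]$. The measures of the sets $\mathcal A_X$ sum to $O(N)$. Put
$$n_X(a,s)=\#\{c\in P\cap X:|\pi_s(c-a)|\le H\}.$$
The class has measure at most $\sum_X\int_{\mathcal A_X}n_X$.

Fix $(a,s)\in\mathcal A_X$, and let $(s,a,b)$ be a link attaining $\ell(a,s)$. Then $|s(a,b)-s|\le H/\ell$. The pair $(a,b)$ is $(H,\ell)$-primitive, because a point $p$ violating primitivity would give a link $(s,a,p)$ with $|x_p-x_a|\le\ell/2$. Define
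$$\Omega_{ab}=\Bigl\{(s',t'):|s'-s(a,b)|\le\frac1{8\ell},\ |t'-\pi_{s'}a|\le\frac\Lambda{16}\Bigr\}.$$
This subset of $[-4,4]\times\mathbb R$ has area $\Lambda/(32\ell)$.

Let $(s',t')\in\Omega_{ab}$ and $|t-\pi_sa|\le H$. Every $c\in P\cap X$ has $R/2\le|x_c-x_a|\le3R$, so $c\ne a,b$. We make three observations.

- We have $f^X_{\Lambda/16}(s',t')=0$. Otherwise some $c\in P\cap X$ has $|\pi_{s'}(c-a)|\le\Lambda/8$. Then $|s(a,c)-s'|\le1/(4\ell)$, so $|\Delta(a,b,c)|\le3/4$, contradicting (4).
- We have $f_W^X(s,t)\lesssim f^X_{16W}(s',t')$. Indeed, $|\pi_sc-t|\le W$ implies
$$|\pi_{s'}c-t'|\le W+H+3R|s-s'|+\Lambda/16\le8W.$$
- We have $n_X(a,s)/H\lesssim f^X_{4H}(s,t)$, since each point counted by $n_X$ has $|\pi_sc-t|\le2H$.

Together these give
$$n_X(a,s)/H\lesssim|g_1^X(s,t)|+|g_2^X(s',t')|.$$
Squaring, and averaging over $t$ and $(s',t')$, we obtain
$$\frac{n_X(a,s)^2}{H^2}\lesssim\frac1H\int_{|t-\pi_sa|\le H}|g_1^X(s,t)|^2\,dt+\frac\ell\Lambda\iint_{\Omega_{ab}}|g_2^X|^2.$$

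Now integrate over $\mathcal A_X$. By (2), the first term contributes $O(\|g_1^X\|^2)$. In the second term, each primitive pair arises for a set of $s$ of measure at most $2H/\ell$. By Lemma 8 and (16), each point $(s',t')$ belongs to
$$O\bigl((\Lambda+H)/\Gamma(H)\bigr)=O(\Lambda/G^{95})$$
of the sets $\Omega_{ab}$. So the second term contributes $O(HG^{-95}\|g_2^X\|^2)$. By (17),
$$\sum_X\int_{\mathcal A_X}\frac{n_X^2}{H^2}\lesssim\frac{G^7N}H+\frac N{G^{88}}\lesssim\frac N{G^{10}}.$$
Cauchy–Schwarz gives $\sum_X\int_{\mathcal A_X}n_X\lesssim HN/G^5$. This proves (a).

*Proof of (b).* For $r\le r_0$, the required bound follows from $G\le H$. Let $r_0<r\le r_0^{7/4}$.

A pair with $0<|a-c|\le r$ and $|y_c-y_a|\le|x_c-x_a|$ gives links for a set of slopes of measure at least $H/r$. All these links are bad, because $r<r_0^{9/5}/4$. By (a), there are $O(rN/G^3)$ such pairs.

Interchanging the coordinates preserves the hypotheses and gives the same bound for the other pairs. Since $G$ is large, the total is at most $rN/G^2$. ∎

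## 7. Proof of Theorem 1

Put $K=\exp((\log N)^{2\gamma})$, so that $K\ge\log N$. We claim that every strongly admissible $P\subset[0,N)^2$ has fewer than $N/K$ points.

Suppose that $|P|\ge N/K$. Define
$$H_3=F(K^2),\qquad H_2=F(H_3),\qquad H_1=F(H_2),\qquad M=F(H_1).$$
Then $\log F(M)\lesssim(\log K)^{13^5}$. Since $2\gamma\cdot13^5<1$, we have $F(M)\le N$. By Lemma 7, after deleting some points we may assume that all distances in $P$ exceed $M$ and that $|P|\ge N/(2K)$.

**Choosing a scale.** For dyadic $r\in[M,N]$, call an $r$-square *heavy* if it contains at least $r/H_1^3$ points of $P$. The square $[0,N)^2$ is heavy. No $M$-square is heavy, since each contains at most four points.

Assign to each point the smallest heavy square containing it. For some dyadic $\rho>M$, the set $P'$ of points whose assigned square has side $\rho$ satisfies $|P'|\gtrsim N/K^2$. It has two further properties.

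- It meets at most $|P|H_1^3/\rho\le H_1^4N/\rho$ of the $\rho$-squares, because all those it meets are heavy.
- It is $(H_1,\rho)$-sparse. For $r\le M$ there are no pairs to count. For $M<r\le\rho$, choose dyadic $r'\in[r/2,r)$, so that $M\le r'<\rho$. No $r'$-square meeting $P'$ is heavy. Thus a disc of radius $r$ contains $O(r/H_1^3)$ points of $P'$, and there are $O(rN/H_1^3)$ pairs.

**Finding triples.** Apply Proposition 9(b) with $G=H_2$, and then with $G=H_3$. It shows that $P'$ is $(H_2,\rho^{7/4})$-sparse, and then that it is $(H_3,\rho^{49/16})$-sparse.

Now apply Proposition 9(a) with $G=K^2$, $H=H_3$ and $r_0=\rho^{49/16}$. The bad links of $P'$ have measure $O(HN/K^6)$.

For each $s\in[-1,1]$, the set $\pi_sP'$ is covered by $O(N/H)$ intervals of length $H$. By Cauchy–Schwarz, there are $\gtrsim H|P'|^2/N\gtrsim HN/K^4$ ordered pairs projecting into a common interval. Only $O(N)$ of these are equal pairs. Hence the good links have measure $\gtrsim HN/K^4$.

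For a good link $(s,a,c)$, let $b$ attain $\ell(a,s)$. Since $r_0/4\ge\rho^3$ and $r_0^{4/5}\ge\rho^2$, the triple $(a,b,c)$ is counted at slope $s$ in $\mathcal N(P';H,\rho^3,\rho^2)$. Therefore
$$\mathcal N(P';H,\rho^3,\rho^2)\gtrsim HN/K^4.$$

**The contradiction.** Proposition 5(i) applies to $P'$ with $h=H$ and with $H_1^4$ in place of $K$. Its condition $\rho\ge4LH$ holds because $\log(4LH)\lesssim\log^9H_1$, whereas $\log\rho\ge\log^{13}H_1$. It gives
$$\mathcal N(P';H,\rho^3,\rho^2)\lesssim H^2N/H_1^{80}.$$
These two bounds are incompatible, which proves the claim.

Finally, take $n$ points in $[0,1]^2$, with $n$ large. Let $N$ be the least dyadic number with $N\ge4n\exp((\log n)^\gamma)$. Then $n\ge N/K$. Dilating by $N/2$ gives a subset of $[0,N)^2$, which by the claim is not strongly admissible. Hence three of the original points lie in a strip of width
$$4/N\le n^{-1}\exp(-(\log n)^\gamma).\qquad∎$$

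## 8. Proof of Theorem 2

Put $V=\operatorname{vol}(\mathcal K)^{1/d}$. The spanning assumption gives $\operatorname{vol}(\mathcal K)\ge2^d/d!$, so $dV\ge2$. Regev [Re, Theorem 3.1] proved that some central hyperplane contains a fraction
$$\gtrsim\min\bigl(1,\ d^{-1}V^{-d/(d-1)}\bigr)$$
of the integer points of $\mathcal K$. This proves the theorem when $V\le C_0^d$, for any fixed $C_0$. Assume that $V>C_0^d$, with $C_0$ large.

Choose $z\in\mathbb Z^d\setminus\{0\}$ minimizing the support function $h_{\mathcal K}(z)=:w$. Then $w\ge1$. Minkowski's theorem and the Bourgain–Milman inequality $\operatorname{vol}(\mathcal K^\circ)^{1/d}\gtrsim1/(dV)$ [BM] give $w\lesssim dV$.

Let $\mathcal K_j=\{x\in\mathcal K:\langle x,z\rangle=j\}$, let $m_j=|\mathcal K_j\cap\mathbb Z^d|$, and let $\mathcal L=\mathbb Z^d\cap z^\perp$. At most $3w$ of the $m_j$ are nonzero.

Among the integer points of $\mathcal K_j$, at least $m_j/2^{d-1}$ are congruent modulo $2\mathcal L$. If $x_0$ is one of these, then $x\mapsto(x-x_0)/2$ maps them injectively into $\mathcal K_0\cap\mathcal L$. So $m_j\le2^{d-1}m_0$, which proves the theorem if $w\le2^{-d}V$.

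Otherwise $w>(C_0/2)^d$. Every nonzero element of the dual of $\mathcal L$ is the restriction of some $y\in\mathbb Z^d\setminus\mathbb Rz$. By Hahn–Banach, and by rounding $t$ to the nearest integer,
$$h_{\mathcal K_0}(y)=\min_{t\in\mathbb R}h_{\mathcal K}(y+tz)\ge w-w/2.$$
Thus $\mathcal K_0$ has lattice width at least $w$ with respect to $\mathcal L$.

The flatness theorem [KaL] bounds the product of the lattice width and the covering radius by $O(d^2)$. For large $C_0$, the lattice $\mathcal L$ therefore has a fundamental domain $\mathcal F\subset\varepsilon\mathcal K_0$, where $\varepsilon=1/(2d)$.

We have $\mathcal K_j+\mathcal F\subset(1+\varepsilon)\mathcal K$, and by Brunn's theorem the central section is the largest of the parallel sections. Also $(1-\varepsilon)\mathcal K_0\subset(\mathcal K_0\cap\mathcal L)+\mathcal F$. Hence
$$m_j\det\mathcal L\le(1+\varepsilon)^{d-1}\operatorname{vol}_{d-1}(\mathcal K_0),\qquad m_0\det\mathcal L\ge(1-\varepsilon)^{d-1}\operatorname{vol}_{d-1}(\mathcal K_0).$$
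So $m_j\lesssim m_0$ for all $j$, and $\sum_jm_j\lesssim wm_0\lesssim dVm_0$. ∎
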